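\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\I}{\sqrt{-1}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\scA}{\mathcal{A}}
\newcommand{\scB}{\mathcal{B}}
\newcommand{\scD}{\mathcal{D}}
\newcommand{\scG}{\mathcal{G}}
\newcommand{\scK}{\mathcal{K}}
\newcommand{\scO}{\mathcal{O}}
\newcommand{\scP}{\mathcal{P}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\coh}{\operatorname{coh}}
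\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\Hamb}{H_{\mathrm{amb}}}
\newcommand{\Hvan}{H_{\mathrm{van}}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Stokes structures of Fano complete intersections]
{Stokes structures and semiorthogonal decompositions for
Fano complete intersections in Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be a smooth Fano complete intersection in a Grassmannian.
We show that the Stokes decomposition of the quantum connection of $Y$
comes, through the Gamma class, from a semiorthogonal decomposition
of the derived category of $Y$, as conjectured by Sanda and Shamoto.
The proof rests on a Lefschetz theorem for Stokes structures,
which holds for Fano hypersurfaces proportional to the anticanonical class
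in an arbitrary Fano manifold.
\end{abstract}

\maketitle

\section{Introduction} \label{sc:intro}

Let $M$ be a Fano manifold of positive dimension,
equipped with an ample line bundle $\scO(1)$ and a positive integer $r$ such that
$$
 c_1(M) = r h, \qquad h = c_1(\scO(1)).
$$
Write $\star$ for the small quantum product on $H^*(M) = H^*(M; \bC)$
with all Novikov variables set to one,
and put $\mu = (\deg - \dim M)/2$.
The flat sections of the {\em quantum connection} are the solutions of
\begin{equation} \label{eq:qde}
 z \frac{d s}{d z} = \frac{1}{z} \, c_1(M) \star s - \mu s
\end{equation}
on the universal cover of $\bC^\times$.
Let $V = V_M$ be the complexified topological $K$-group of $M$,
odd part included,
which the Chern character identifies with $H^*(M)$.
Following \cite{Ir1, KKP, GGI}, we attach to $E \in V$ the solution
\begin{equation} \label{eq:sE}
\begin{split}
 s_E(z) &= (2 \pi)^{- \dim M / 2} \, T(z)^{-1} z^{-\mu} z^{c_1(M)} \gamma_E, \\
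 \gamma_E &= \widehat{\Gamma}_M \cup (2 \pi \I)^{\deg/2} \ch E.
\end{split}
\end{equation}
Here $\widehat{\Gamma}_M$ is the product of $\Gamma(1 + \delta)$
over the Chern roots $\delta$ of the tangent bundle,
and $T(z)$ is the series of two-point descendants
recalled in Section \ref{sc:hyp}.
We identify $V$ with the space of solutions of \eqref{eq:qde} in this way.

Call a function {\em moderate} on a sector
if it is $O(|z|^{-N})$ there as $z \to 0$ for some $N$.
A phase $\phi \in \bR$ is {\em admissible}
if $e^{\I \phi}$ is not parallel to the difference
of any two distinct eigenvalues of $c_1(M) \star$.
The connection \eqref{eq:qde} is of exponential type \cite{PS, Ch},
so that an admissible phase gives the {\em Stokes decomposition}
$V = \bigoplus_u A_u(\phi)$,
where $u$ runs over the eigenvalues and
$$
 A_u(\phi) = \{ s \mid e^{u/z} s(z)
  \text{ is moderate on } |\arg z - \phi| \le \pi/2 \}.
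$$
On the other hand,
the Hochschild homology of an admissible subcategory $\scA \subset D^b \coh M$
gives a subspace $[\scA] \subset V$
through the Hochschild--Kostant--Rosenberg isomorphism.
Sanda and Shamoto \cite{SS} proposed an extension
of Dubrovin's conjecture \cite{Du}
to quantum cohomology which need not be semisimple.
They phrase it as an isomorphism of mutation systems.
Since \eqref{eq:sE} respects the pairings,
it comes down to the following statement.

\begin{conjecture}[Dubrovin type conjecture] \label{cj:SS}
For an admissible phase $\phi$,
there is a semiorthogonal decomposition
$D^b \coh M = \langle \scA_u \rangle_u$,
ordered by decreasing $\operatorname{Im}(u e^{-\I \phi})$,
such that $[\scA_u] = A_u(\phi)$ for every eigenvalue $u$.
\end{conjecture}

Our main result is the following:

\begin{theorem} \label{th:main}
Conjecture \ref{cj:SS} holds for every smooth complete intersection
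of hypersurfaces of degrees $a_1, \dots, a_p$
in the Grassmannian $\Gr(k,n)$ with $a_1 + \dots + a_p < n$.
\end{theorem}

This covers all Fano complete intersections in projective spaces,
those of index one included,
as well as ordinary Gushel--Mukai varieties of dimension at least three
and the Debarre--Voisin hyperplane section of $\Gr(3,10)$.

Theorem \ref{th:main} is deduced from a statement
about an arbitrary Fano manifold $X$ with $c_1(X) = r h$.
Let $\iota : Y \hookrightarrow X$ be a smooth member of $|\scO(a)|$,
where $0 < a < r$ and $\dim Y > 0$.
Put $c_X = 0$, and
\begin{equation} \label{eq:c}
 c_Y =
 \begin{cases}
  a! \, \langle \psi^{a-1} [\mathrm{pt}] \rangle^X_{0,1,1} & r - a = 1, \\
  0 & r - a > 1,
 \end{cases}
\end{equation}
where degrees of curves are measured by $h$.
For $M = X$ or $Y$, $\theta \in \bR$ and $t > 0$,
let $F_M(\theta, t) \subset V_M$ be the space of solutions $s$ such that
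$$
 \exp \big( (t e^{\I \theta} - c_M)/z \big) \, s(z)
 \ \text{ is moderate on } \ |\arg z - \theta| \le \pi/2.
$$
We will see in Section \ref{sc:radial}
that these spaces determine the Stokes decomposition.

\begin{theorem} \label{th:lefschetz}
For any $\theta \in \bR$ and $t > 0$,
restriction of $K$-classes gives an isomorphism
$$
 \iota^* : F_X(\theta, t) \xrightarrow{\ \sim\ } F_Y(\theta', t')
$$
preserving the Euler form, where
\begin{equation} \label{eq:prime}
 \theta' = \frac{r \theta}{r-a}, \qquad
 t' = (r-a) \big( a^a (t/r)^r \big)^{1/(r-a)}.
\end{equation}
\end{theorem}

Katzarkov, Kontsevich and Pantev \cite{KKP} conjecture
that the Stokes filtrations of \eqref{eq:qde} are defined over $\bQ$
for the rational structure coming from $K$-theory.
Theorem \ref{th:lefschetz} shows that this property is inherited:

\begin{corollary} \label{cr:KKP}
If the Stokes filtrations of $X$ are defined over $\bQ$,
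then so are those of $Y$.
\end{corollary}

Sanda and Shamoto \cite{SS} proved their conjecture
for a class of complete intersections of index at least two in projective spaces.
When the quantum cohomology is semisimple,
it is closely related to Gamma conjecture II,
proved for Grassmannians by Galkin, Golyshev and Iritani \cite{GGI};
see \cite{HKLS} for Milnor hypersurfaces and a recent account of the subject.
The closest precedent for Theorem \ref{th:lefschetz}
is due to Galkin and Iritani \cite{GI}.
They write the quantum Lefschetz theorem as a Laplace transform
(cf.~also \cite{Ir2, GZ})
and show that it is compatible with Gamma conjecture I,
which concerns the largest eigenvalue.
The new point here is that all eigenvalues are treated,
with no assumption of semisimplicity.
Our method needs the class of $Y$ to be proportional to $c_1(X)$,
and Conjecture \ref{cj:SS} remains open for general Fano manifolds.

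The plan of the proof comes from Tanab\'e and Ueda \cite[Section 5]{TU}.
They find the Stokes matrix of a weighted projective space
by passing, through a Laplace transform,
to the hypergeometric equation of its anticanonical hypersurface.
There a cyclically symmetric system of vanishing cycles
is matched with restrictions of exceptional objects,
and the Euler forms of the two spaces are compared by the Koszul resolution.
We run this argument from the ambient space to the hypersurface,
with a transform of fractional order $a/r$.
The equations are no longer hypergeometric,
and an estimate of the transform
takes the place of the rigidity used in \cite{TU}.
On the categorical side we use the restriction of Lefschetz collections
as in Kuznetsov \cite{Ku1};
that such collections should reflect the non-zero eigenvalues
was predicted by Kuznetsov and Smirnov \cite{KS}.

The paper is arranged as follows.
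Section \ref{sc:radial} reduces Conjecture \ref{cj:SS}
to the existence of what we call a radial collection.
In Section \ref{sc:hyp}, we prove Theorem \ref{th:lefschetz}
and show that radial collections restrict to hypersurfaces.
In Section \ref{sc:Gr}, we construct a radial collection on every Grassmannian,
which gives Theorem \ref{th:main}.

\section{Stokes filtrations and radial collections} \label{sc:radial}

Fix a constant $c$, which is zero unless $r = 1$.
From now on we multiply all solutions by $e^{-c/z}$.
This replaces $c_1(M) \star$ with $c_1(M) \star + c$
and merely relabels the spaces $A_u(\phi)$.
An {\em eigenvalue} will mean an eigenvalue of this operator,
and $m(u)$ denotes its algebraic multiplicity.
Thus $F(\theta, t)$ consists of the solutions $s$ such that
$\exp(t e^{\I \theta}/z) s$ is moderate on $|\arg z - \theta| \le \pi/2$.

We use three standard facts.
First, one has
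\begin{align}
 \big( s_E(e^{-\pi \I} z), s_{E'}(z) \big) &= \chi(E, E'), \label{eq:pairing} \\
 s_{E \otimes \scO(1)}(z) &= e^{2 \pi \I \mu / r} s_E(e^{2 \pi \I / r} z),
 \label{eq:twist}
\end{align}
where $(\ ,\ )$ is the Poincar\'e pairing and
$$
 \chi(E, E') = \int_M (e^{\pi \I \deg/2} \ch E) \cup \ch E' \cup \mathrm{Td}_M
$$
is the Euler form \cite{Ir1, GGI}.
For a subspace $W$, we write
$W^\perp = \{ E \mid \chi(W, E) = 0 \}$ and
${}^\perp W = \{ E \mid \chi(E, W) = 0 \}$,
and similarly for subcategories.

Second, if $\langle \scA, \scB \rangle$ is a semiorthogonal pair
of admissible subcategories, then
$$
 [\langle \scA, \scB \rangle] = [\scA] \oplus [\scB], \qquad
 \chi([\scB], [\scA]) = 0,
$$
and an exceptional object contributes the line spanned by its class
\cite{Ku2, SS}.
In particular,
$[\scA^\perp] = [\scA]^\perp$ and
$[\scB] = [\langle \scA, \scB \rangle] \cap {}^\perp [\scA]$.

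Third, the connection is formally a direct sum
of regular singular connections twisted by $e^{-u/z}$.
This is proved in \cite{PS} when $M$ has a smooth anticanonical divisor,
and in \cite{Ch} in general.
For admissible $\phi$,
the formal decomposition lifts to a neighborhood of the sector
$|\arg z - \phi| \le \pi/2$ \cite[Section 8]{HS}.
Hence $\dim A_u(\phi) = m(u)$.
Moreover, if $s = \sum_u s_u$ with $s_u \in A_u(\phi)$,
then $\| s(z) \|$ agrees on this sector with $\sum_{s_u \ne 0} |e^{-u/z}|$,
up to a factor bounded above and below by powers of $|z|$.

For $\alpha, t \in \bR$, put $\ell_\alpha(u) = \Re(u e^{-\I \alpha})$
and define the {\em Stokes filtration} by
$$
 V_\alpha^{\ge t} = \{ s \mid e^{t/|z|} s(z)
  \text{ is moderate on the ray } \arg z = \alpha \}
$$
and $V_\alpha^{> t} = \bigcup_{\tau > t} V_\alpha^{\ge \tau}$.
The third fact gives
\begin{equation} \label{eq:split}
 V_\alpha^{\ge t} = \bigoplus_{\ell_\alpha(u) \ge t} A_u(\phi)
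 \qquad \text{for } |\alpha - \phi| \le \pi/2.
\end{equation}
The left hand side of \eqref{eq:pairing} is constant,
so it vanishes if it decays along a ray.
By counting dimensions, one obtains
\begin{equation} \label{eq:orth}
 V_\alpha^{\ge t} = \big( V_{\alpha - \pi}^{> -t} \big)^\perp, \qquad
 V_{\alpha - \pi}^{\ge -t} = {}^\perp \big( V_\alpha^{> t} \big).
\end{equation}
If $\phi$ is admissible and $\alpha = \phi + \pi/2$,
then $\ell_\alpha$ separates the eigenvalues, and
\begin{equation} \label{eq:block}
 A_u(\phi) = V_\alpha^{\ge t} \cap V_{\alpha - \pi}^{\ge -t}
  = V_\alpha^{\ge t} \cap {}^\perp \big( V_\alpha^{> t} \big),
 \qquad t = \ell_\alpha(u).
\end{equation}

\begin{lemma} \label{lm:F}
Let $\theta \in \bR$ and $t > 0$.
\begin{enumerate}
 \item The dimension of $F(\theta, t)$ is $\sum_{\tau \ge t} m(\tau e^{\I \theta})$,
 and $\chi$ is non-degenerate on $F(\theta, t)$.
 \item A solution belongs to $F(\theta, t)$ if and only if
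 it belongs to $V_\alpha^{\ge t \cos(\alpha - \theta)}$
 for a dense set of $\alpha \in (\theta - \pi/2, \theta + \pi/2)$.
 \item One has $\chi(F(\theta_1, t_1), F(\theta_2, t_2)) = 0$
 if $0 < \theta_2 - \theta_1 < 2 \pi$.
 \item For any $\alpha$, one has
 $V_\alpha^{\ge t} = \bigoplus_{|\theta - \alpha| < \pi/2}
  F(\theta, t / \cos(\alpha - \theta))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a small $\epsilon > 0$,
and let $W_\pm$ be the sum of $A_u(\theta \pm \epsilon)$
over the eigenvalues on the half-line $[t, \infty) e^{\I \theta}$.
Suppose that $s \in V_\alpha^{\ge t \cos(\alpha - \theta)}$
for a dense set of $\alpha$ with $|\alpha - \theta| \le \pi/2 - \epsilon$.
By \eqref{eq:split},
every $u$ occurring in the decomposition of $s$
for the phase $\theta \pm \epsilon$
satisfies $\ell_\alpha(u - t e^{\I \theta}) \ge 0$ for these $\alpha$.
There are only finitely many eigenvalues,
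so for small $\epsilon$ this forces $u$ to lie on the half-line.
Hence $s \in W_+ \cap W_-$.
Elements of $W_+$ and of $W_-$ satisfy the assumption on $s$,
so that $W_+ = W_-$.
This space is contained in $F(\theta, t)$,
since the sectors for $\theta \pm \epsilon$ together cover the one for $\theta$.
We obtain $F(\theta, t) = W_+$ and (2).
The Stokes decomposition is semiorthogonal by \eqref{eq:block},
so that $\chi$ is non-degenerate on any sum of its summands,
and (1) follows.

For (3), choose $\alpha$ with $|\alpha - \pi - \theta_1| < \pi/2$
and $|\alpha - \theta_2| < \pi/2$, and use \eqref{eq:orth}.
The sum in (4) is direct by (1) and (3).
It is contained in the left hand side and has the same dimension.
\end{proof}

\begin{definition} \label{df:radial}
A {\em radial collection} on $M$ assigns to every $\theta \in \bR$
an exceptional collection $\bE(\theta) = (E_1, \dots, E_l)$ in $D^b \coh M$,
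possibly empty, with the following properties.
\begin{enumerate}
 \item[(R1)] The eigenvalues on $\bR_{>0} e^{\I \theta}$,
 counted with multiplicity, are $l$ in number.
 If $t_1 \ge \dots \ge t_l$ are their absolute values,
 then the class of $E_j$ belongs to $F(\theta, t_j)$.
 We write $u(E_j) = t_j e^{\I \theta}$.
 \item[(R2)] One has $\Ext^*(\bE(\theta_1), \bE(\theta_2)) = 0$
 if $0 < \theta_2 - \theta_1 < 2 \pi$.
 \item[(R3)] One has
 $\langle \bE(\theta) \rangle \otimes \scO(1)
  = \langle \bE(\theta - 2 \pi / r) \rangle$.
\end{enumerate}
\end{definition}

\begin{proposition} \label{pr:criterion}
If $M$ has a radial collection, then Conjecture \ref{cj:SS} holds for $M$.
\end{proposition}

\begin{proof}
The classes of an exceptional collection are linearly independent.
Hence the $E_j \in \bE(\theta)$ with $t_j \ge t$
form a basis of $F(\theta, t)$ by Lemma \ref{lm:F}(1).
Let $\phi$ be admissible and put $\alpha = \phi + \pi/2$.
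Define
\begin{align*}
 \scD^t &= \big\langle E \in \bE(\theta) \ \big| \
   |\theta - \alpha| < \pi/2, \ \ell_\alpha(u(E)) \ge t \big\rangle
   & &\text{for } t > 0, \\
 \scD^t &= \big\langle E \in \bE(\theta) \ \big| \
   |\theta - \alpha + \pi| < \pi/2, \ \ell_\alpha(u(E)) < t \big\rangle^\perp
   & &\text{for } t \le 0.
\end{align*}
By (R2), each set of generators is an exceptional collection
when ordered by decreasing $\theta$,
and $\scD^t$ decreases as $t$ increases, also across $t = 0$.
We thus have a finite chain of admissible subcategories
from $D^b \coh M$ to zero,
which jumps only at $0$ and at the numbers $\ell_\alpha(u)$.
Lemma \ref{lm:F}(4) and \eqref{eq:orth} give
$[\scD^t] = V_\alpha^{\ge t}$ for all $t$.

The categories $\scD^t \cap {}^\perp \scD^{t + 0}$
form a semiorthogonal decomposition, ordered by decreasing $t$.
By \eqref{eq:block},
the one at $t = \ell_\alpha(u) = \operatorname{Im}(u e^{-\I \phi})$
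gives the subspace $A_u(\phi)$.
If no eigenvalue satisfies $\ell_\alpha(u) = 0$,
then the one at $t = 0$ gives the zero subspace,
and we merge it with an adjacent component.
\end{proof}

\section{Quantum connections of hypersurfaces} \label{sc:hyp}

This section contains the proof of Theorem \ref{th:lefschetz}.
We apply Section \ref{sc:radial} to $X$ with the constant $0$,
and to $Y$ with the constant $c = c_Y$ and with $r - a$ in place of $r$.

Define $T_0 = \mathrm{id}$ and, for $d > 0$,
$$
 (T_d(z) \xi, \xi')
  = \Big\langle \xi, \frac{\xi'}{z - \psi} \Big\rangle^X_{0,2,d}.
$$
Put $T(q, z) = q^{h/z} \sum_{d \ge 0} q^d T_d(z)$ and $T(z) = T(1, z)$.
Let $Q(q) = \sum_d q^d Q_d$ be the operator of quantum multiplication by $h$,
with curves of degree $d$ weighted by $q^d$,
and put $D = z q \, \partial / \partial q$.
One has
\begin{equation} \label{eq:T}
\begin{gathered}
 D \, T(q,z) = T(q,z) Q(q), \qquad
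 (T(z)^{-1} \xi, \xi') = (\xi, T(-z) \xi'), \\
 T_d(\pm z) = z^{-rd} z^{-\mu} T_d(\pm 1) z^{\mu}.
\end{gathered}
\end{equation}
The corresponding series for $Y$ is denoted by $T^Y$.
Set
$$
 I(q, z) = q^{h/z} \sum_{d \ge 0} q^d \prod_{j=1}^{ad} (a h + j z) \, T_d(z).
$$

We use the quantum Lefschetz theorem in the following form:
there is $B(q,z) \in \operatorname{End}(H^*(X))[q,z]$,
with $B(0,z) = \mathrm{id}$ and
homogeneous of degree zero for $\deg z = \deg h = 1$ and $\deg q = r - a$,
such that
\begin{equation} \label{eq:QL}
 \iota^* I(q,z) = e^{c q / z} \, T^Y(q,z) \, \iota^* B(q,z).
\end{equation}
Indeed, by \cite[Theorem 2]{CG}
the hypergeometric modification of the big $J$-function of $X$
lies on the Lagrangian cone of the theory twisted by the Euler class of $\scO(a)$.
Its value at the parameter $h \log q$ is
$$
 z I(q,z) 1 = z + h \log q + c q + O(1/z)
$$
by homogeneity and \eqref{eq:c},
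and its partial derivatives there are the columns of $I(q,z)$.
These are tangent to the cone.
Hence they are combinations, polynomial in $z$,
of the columns of the twisted operator $T$ at $h \log q + c q$.
As $\scO(a)$ is convex, the non-equivariant limit exists,
and $\iota^*$ intertwines the twisted operator with $T^Y$
(\cite{KiKP}, \cite[Section 2]{Ir2}).
This gives \eqref{eq:QL}.
Note that $B - \mathrm{id}$ strictly lowers the cohomological degree,
so that $B^{-1}$ is also polynomial.

Put $\Hamb = \iota^* H^*(X)$.
By the weak and hard Lefschetz theorems,
there is an orthogonal decomposition $H^*(Y) = \Hamb \oplus \Hvan$
with $\Hvan \subset H^{\dim Y}(Y)$.
Equation \eqref{eq:QL} shows that $T^Y$ preserves $\Hamb$.
So does quantum multiplication by $h$,
which is self-adjoint and therefore preserves $\Hvan$ as well.
The operator whose eigenvalues we need is
$c_1(Y) \star + c = (r-a)(h \star + c)$.
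The next lemma is known for hypersurfaces in projective spaces (cf.~\cite{Sh}).

\begin{lemma} \label{lm:van}
The operator $h \star + c$ vanishes on $\Hvan$.
\end{lemma}

\begin{proof}
Since $\Hvan$ lies in a single degree,
only curves of degree $d$ with $(r-a) d = 1$ contribute.
We may therefore assume $r = a + 1$,
and have to show that
$\langle \xi, \xi' \rangle^Y_{0,2,1} = - c \, (\xi, \xi')$
for $\xi, \xi' \in \Hvan$.

Let $S$ be the space of unmarked stable maps $f$ to $X$
of genus zero and degree one.
All of them have domain $\bP^1$.
The universal curve $C \to S$ is the space of one-pointed maps,
and $C \times_S C$ is the space of two-pointed maps $(f, x_1, x_2)$.
Both virtual classes are pulled back from $S$.
Let $\Delta \subset C \times_S C$ be the diagonal divisor.

The equation of $Y$ gives a section of the bundle on $C \times_S C$
with fiber $H^0(f^* \scO(a))$.
By \cite{KiKP}, its localized top Chern class cuts out
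the virtual class of the space of two-pointed maps to $Y$.
Filter this bundle by vanishing along $x_1$ and along $x_1 + x_2$.
The graded pieces are
$$
 \ev_1^* \scO(a), \qquad \ev_2^* \scO(a) \otimes \scO(-\Delta), \qquad \scK,
$$
where $\scK$ has rank $a - 1$.
On $\ev_1^{-1}(Y)$,
the pull-back by $\ev_2$ of the equation of $Y$
is the product of the induced section of the second piece
and the equation of $\Delta$.
Intersection with pseudo-divisors is additive \cite[Chapter 2]{Fu1}.
Hence the push-forward to $Y \times Y$ of the virtual class for $Y$ is
\begin{multline*}
 (\iota \times \iota)^* (\ev_1 \times \ev_2)_*
  \big( c_{a-1}(\scK) \cap [C \times_S C]^\vir \big) \\
 - \delta_* \iota^* \ev_* \big( c_{a-1}(\scK|_\Delta) \cap [C]^\vir \big),
\end{multline*}
where $\delta : Y \to Y \times Y$ is the diagonal.
The first term pairs to zero with $\xi \otimes \xi'$.
In the second term, $[C]^\vir$ has dimension $\dim X + a - 1$,
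so that the class pushed forward to $X$ is a multiple of $[X]$.
The filtration by the order of vanishing shows that
$\scK|_\Delta$ has Chern roots $a \ev^* h + j \psi$ for $2 \le j \le a$.
The multiple is therefore
$a! \langle \psi^{a-1} [\mathrm{pt}] \rangle^X_{0,1,1} = c$.
\end{proof}

\begin{lemma} \label{lm:spectrum}
With the notation of \eqref{eq:prime}, one has
$m_Y(t' e^{\I \theta'}) \le m_X(t e^{\I \theta})$.
\end{lemma}

\begin{proof}
By homogeneity,
$\det(x - Q(q)) = x^{N_0} \prod_j (x^r - \lambda_j q)$
for some non-zero numbers $\lambda_j$.
For $u \ne 0$,
the multiplicity $m_X(u)$ is the number of $j$ with $\lambda_j = (u/r)^r$.

The first equation in \eqref{eq:T} reads
$(h + e z) T_e = \sum_d T_{e-d} Q_d$ for all $e \ge 0$.
Multiplying it by $\prod_{j=1}^{ae} (a h + j z)$, we obtain
$$
 D I = \sum_d \prod_{j=0}^{ad-1} (a D - j z) \, (q^d I) \, Q_d.
$$
Substitute \eqref{eq:QL}, cancel $e^{cq/z} T^Y$,
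and then put $z = 0$ and $q = 1$.
The result is
$$
 P B_0 = \sum_d (a P)^{ad} B_0 Q_d,
$$
where $P$ is the operator $h \star + c$ on $\Hamb$
and $B_0 = \iota^* B(1,0)$ is surjective onto $\Hamb$.
Hence $\Hamb$, as a $\bC[x]$-module on which $x$ acts by $P$,
is a quotient of the cokernel of $x - Q((a x)^a)$ on $H^*(X)[x]$.
The characteristic polynomial of $P$ therefore divides
$$
 \det \big( x - Q((a x)^a) \big)
  = x^{N_0} \prod_j x^a (x^{r-a} - a^a \lambda_j).
$$
The numbers $u = t e^{\I \theta}$ and $u' = t' e^{\I \theta'}$ satisfy
$(u'/(r-a))^{r-a} = a^a (u/r)^r$,
so that the claim follows from Lemma \ref{lm:van}.
\end{proof}

Put $b = a/r$.
A {\em Hankel contour} is a path in $|\arg y| < \pi$
which comes horizontally from $-\infty$,
goes around the origin counterclockwise, and returns horizontally.

\begin{lemma} \label{lm:Hankel}
For $E \in V_X$ and $\xi \in H^*(X)$, one has
\begin{equation} \label{eq:Hankel}
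 \big( s_{\iota^* E}(z), \iota^* B(1,-z) z^{-\mu} \xi \big)
 = \frac{(2 \pi z)^{1/2}}{2 \pi \I}
   \int e^y \big( v^{-\mu} s_E(1/v), \xi \big) \, d y,
\end{equation}
where $v = z^{b-1} y^b$, the operator $\mu$ is that of $X$,
and the integral is over a Hankel contour.
\end{lemma}

\begin{proof}
Since $\mu$ is anti-self-adjoint, \eqref{eq:sE} and \eqref{eq:T} give
\begin{equation} \label{eq:ZX}
 (2 \pi)^{\dim X/2} \big( z^\mu s_E(z), \xi \big)
  = \sum_d \int_X z^{r(h-d)} \gamma_E \cup T_d(-1) \xi.
\end{equation}
On $Y$, one has $\gamma_{\iota^* E} = \iota^*(\gamma_E / \Gamma(1 + a h))$.
Using \eqref{eq:QL}, the formula $\int_Y \iota^*(-) = \int_X a h \cup (-)$,
and the identity
$$
 \frac{a h \prod_{j=1}^{ad} (a h - j)}{\Gamma(1 + a h)}
  = \frac{1}{\Gamma(a(h-d))},
$$
one finds in the same way that the left hand side of \eqref{eq:Hankel} is
$$
 (2 \pi)^{- \dim Y/2} z^{1/2}
 \sum_d \int_X \frac{z^{(r-a)(h-d)}}{\Gamma(a(h-d))} \gamma_E \cup T_d(-1) \xi.
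$$
Now insert Hankel's formula
$1/\Gamma(\sigma) = (2 \pi \I)^{-1} \int e^y y^{-\sigma} d y$,
note that $z^{(r-a)(h-d)} y^{-a(h-d)} = v^{-r(h-d)}$,
and compare with \eqref{eq:ZX}.
It remains to justify the exchange of the sum and the integral.
By \eqref{eq:qde}, the series $\sum_d v^{rd} T_d(-1)$
is an entire function of exponential type.
Cauchy's estimate then bounds $\sum_d |v|^{rd} \| T_d(-1) \|$ by $C e^{C|v|}$,
which suffices since $b < 1$.
\end{proof}

The following estimate is the main step.

\begin{lemma} \label{lm:estimate}
One has $\iota^* F_X(\theta, t) \subset F_Y(\theta', t')$.
\end{lemma}

\begin{proof}
Let $E \in F_X(\theta, t)$.
The solution $s_{\iota^* E}$ takes values in $\Hamb$,
on which the pairing is non-degenerate, and $B^{-1}$ is polynomial.
It is therefore enough to estimate the integral in \eqref{eq:Hankel}.
Put
$$
 w = e^{\I \theta'} / z, \qquad
 \omega = e^{\I \theta} v = w^{1-b} y^b, \qquad
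 f(\omega) = s_E(1/v),
$$
where we have used $(1-b) \theta' = \theta$.
There are constants $C$ and $N$ such that, for $|\omega| \ge 1$,
\begin{align}
 \| f(\omega) \| &\le C |\omega|^N e^{- t \Re \omega}
  & &\text{if } |\arg \omega| \le \pi/2, \label{eq:f1} \\
 \| f'(\omega) \| &\le C \| f(\omega) \|
  & &\text{for any } \arg \omega, \label{eq:f2}
\end{align}
the second inequality coming from \eqref{eq:qde}.
We must bound the integral by a power of $|w|$ times $e^{- t' \Re w}$
for $|w| \ge 1$ and $|\arg w| \le \pi/2$.

Put $\eta = (b t)^{1/(1-b)}$, so that $t \eta^b - \eta = t'$.
Fix $R \ge 1$ with $C R^{b-1} \le 1/2$.
Take the Hankel contour made of the vertical segment
$$
 \Re y = 1 + \eta \Re w, \qquad |\operatorname{Im} y| \le R |w|
$$
and the two horizontal half-lines going left from its endpoints.
Along this contour $|\omega| \ge 1$ and $\arg \omega$ is bounded,
so that $\| v^{-\mu} \|$ is bounded by a constant times a power of $|w y|$.

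On the vertical segment, one has $|\arg \omega| \le \pi/2$,
and the concavity of $\log \cos$ gives
$$
 \Re \omega \ge (\Re w)^{1-b} (\Re y)^b \ge \eta^b \Re w.
$$
Hence \eqref{eq:f1} yields
$\| e^y f(\omega) \| \le C' |w|^N e^{- t' \Re w}$ there.
On the horizontal half-lines, one has
$|d \omega / d y| = b |w/y|^{1-b} \le R^{b-1}$.
By \eqref{eq:f2} and Gronwall's inequality,
$\| f \|$ grows at most by the factor $e^{\rho/2}$
at distance $\rho$ from the corner,
whereas $|e^y|$ decreases by the factor $e^{-\rho}$.
The half-lines thus also contribute
at most a power of $|w|$ times $e^{- t' \Re w}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lefschetz}]
The Koszul resolution of $\scO_Y$ gives
$$
 \chi_Y(\iota^* E, \iota^* E') = \chi_X(E, E') - \chi_X(E, E' \otimes \scO(-a)).
$$
If $E, E' \in F_X(\theta, t)$,
then $E' \otimes \scO(-a) \in F_X(\theta + 2 \pi b, t)$ by \eqref{eq:twist},
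and the last term vanishes by Lemma \ref{lm:F}(3).
Hence the map in Lemma \ref{lm:estimate} preserves the Euler form.
It is injective by Lemma \ref{lm:F}(1),
and then surjective by Lemmas \ref{lm:F}(1) and \ref{lm:spectrum}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cr:KKP}]
The spaces $F_X(\theta, t)$ are rational by Lemma \ref{lm:F}(2),
and hence so are the spaces $F_Y(\theta', t')$.
By Lemma \ref{lm:F}(4) and \eqref{eq:orth},
each step of a Stokes filtration of $Y$ is a sum of such spaces
or the orthogonal of such a sum.
All these spaces are graded by parity,
and on each parity $\chi$ is a constant multiple of a rational form.
\end{proof}

\begin{proposition} \label{pr:restrict}
If $X$ has a radial collection, then so does $Y$.
\end{proposition}

\begin{proof}
Let $\bE_Y(\theta')$ be the derived restriction of $\bE_X(\theta)$.
Take $E \in \bE_X(\theta_1)$ and $E' \in \bE_X(\theta_2)$
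with $0 \le \theta_2' - \theta_1' < 2 \pi$,
that is, $0 \le \theta_2 - \theta_1 < 2 \pi (1-b)$.
By (R3), the object $E' \otimes \scO(-a)$
lies in $\langle \bE_X(\theta_2 + 2 \pi b) \rangle$,
so that $\Ext^*(E, E' \otimes \scO(-a)) = 0$ by (R2).
The Koszul resolution then gives
$$
 \Ext^*_Y(\iota^* E, \iota^* E') \cong \Ext^*_X(E, E').
$$
Hence the $\bE_Y(\theta')$ are exceptional collections satisfying (R2).
Property (R1) follows from Theorem \ref{th:lefschetz} and Lemma \ref{lm:F}(1).
Property (R3) holds because a shift of $\theta$ by $2 \pi / r$
is a shift of $\theta'$ by $2 \pi / (r-a)$.
\end{proof}

\section{Exceptional collections on Grassmannians} \label{sc:Gr}

Let $G = \Gr(k,n)$ be the Grassmannian of $k$-dimensional subspaces of $\bC^n$,
with tautological subbundle $U$ and $\scO(1) = \det U^\vee$, so that $r = n$.
The goal of this section is the following:

\begin{proposition} \label{pr:Gr}
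The Grassmannian $G$ has a radial collection.
\end{proposition}

For a set $I = \{ i_1 > \dots > i_k \}$ of integers,
let $E_I$ be the Schur functor $\Sigma^{\lambda(I)} U^\vee$
with $\lambda(I)_p = i_p - k + p$. Put
$$
 \theta_i = - \frac{2 \pi}{n} \Big( i - \frac{k-1}{2} \Big), \qquad
 u_I = n \sum_{i \in I} e^{\I \theta_i}.
$$
We say that $I$ is {\em adapted} to $\beta \in \bR$
if $|\theta_i - \beta| \le \pi$ for all $i \in I$.
We call $\beta$ a {\em wall} if $\beta = \theta_i - \pi$ for some $i \in \bZ$.
If $\beta$ is not a wall,
then every $k$-element subset $\sI \subset \bZ / n \bZ$
has a unique lift $I$ adapted to $\beta$.
We write $E_\sI(\beta) = E_I$ and $u_\sI = u_I$;
the latter does not depend on $\beta$.
These lifts lie in a fixed set of $n$ consecutive integers.
Hence the bundles $E_\sI(\beta)$, suitably ordered,
form Kapranov's full exceptional collection \cite{Ka}
twisted by a line bundle.

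\begin{lemma} \label{lm:Satake}
The eigenvalues for $G$, with multiplicity, are the numbers $u_\sI$.
If $\beta$ is not a wall,
then the classes $E_\sI(\beta)$ with $\ell_\beta(u_\sI) > t$
form a basis of $V_\beta^{> t}$.
\end{lemma}

\begin{proof}
By the quantum Satake correspondence \cite[Section 6]{GGI},
the quantum connection of $G$ is the $k$-th exterior power
of that of $\bP^{n-1}$ at $q = (-1)^{k-1}$.
Under this identification,
$\gamma_{E_I}$ is a non-zero multiple of
$$
 \bigwedge_{i \in I} \widehat{\Gamma}_{\bP^{n-1}} \,
  e^{2 \pi \I (i - (k-1)/2) h}.
$$
The first assertion follows.
Moreover, as in \eqref{eq:twist},
the solution $s_{E_I}$ is a multiple of
$$
 \bigwedge_{i \in I} e^{- \I \theta_i \mu} s_{\scO}(e^{- \I \theta_i} z),
$$
where $s_\scO$ is the solution for the structure sheaf of $\bP^{n-1}$.
Up to powers of $z$, the components of $s_\scO$
are iterated derivatives, with respect to $\log z$, of
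$$
 \sum_{d \ge 0} \operatorname*{Res}_{\sigma = -d} \Gamma(\sigma)^n z^{n \sigma}
  = G^{n,0}_{0,n}(z^{-n} \mid 0, \dots, 0).
$$
Barnes' asymptotic expansion of this function
holds for $|\arg z| < \pi + \pi/n$ (\cite[Section 5.7]{Lu}, cf.~\cite{Gu}),
and shows that $e^{n/z} s_\scO$ is moderate on $|\arg z| \le \pi$.
Therefore $E_I \in V_\beta^{\ge \ell_\beta(u_I)}$
whenever $I$ is adapted to $\beta$.
The second assertion follows from \eqref{eq:split} by counting dimensions.
\end{proof}

The next lemma lifts \eqref{eq:orth} to the derived category.

\begin{lemma} \label{lm:vanishing}
Suppose that $I$ is adapted to $\beta - \pi$,
that $J$ is adapted to $\beta$,
and that $\ell_\beta(u_J) > \ell_\beta(u_I)$.
Then $\Ext^*(E_I, E_J) = 0$.
\end{lemma}

\begin{proof}
For $i \in I$ and $j \in J$, put
$x = \theta_i - \beta \in [-2\pi, 0]$ and $y = \theta_j - \beta \in [-\pi, \pi]$.
If $j \ge i$, then $-\pi \le y \le x \le 0$.
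If $j \le i - n$, then $0 \le x + 2 \pi \le y \le \pi$.
In both cases $\cos y \le \cos x$.
The assumption thus shows that every bijection between $I$ and $J$
contains a pair with $-n < j - i < 0$.

By the Frobenius--K\"onig theorem,
there are subsets of $I$ and of $J$, with $k+1$ elements in total,
such that $-n < j - i < 0$ for all pairs taken from them.
We may take them to consist of consecutive elements,
say $\{ i_p, \dots, i_{p'} \}$ and $\{ j_l, \dots, j_{l'} \}$.
Then
$$
 j_l - i_{p'} \le -1, \qquad j_{l'} - i_p \ge 1 - n,
$$
and the number $e = l + k - p' = l' + 1 - p$ lies between $1$ and $k$.

Let $\Sigma^\nu U^\vee$ be a summand of $E_I^\vee \otimes E_J$.
Recall Weyl's inequalities \cite{Fu2}:
if the representation of $GL_k$ with highest weight $\nu$
occurs in the tensor product of those with highest weights $\kappa$ and $\kappa'$,
then $\nu_{f+g-1} \le \kappa_f + \kappa'_g$
and $\nu_{f+g-k} \ge \kappa_f + \kappa'_g$
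whenever the indices are in range.
Take $\kappa = \lambda(J)$ and $\kappa'_g = - \lambda(I)_{k+1-g}$. This gives
$$
 e - n \le \lambda(J)_{l'} - \lambda(I)_p \le \nu_e
  \le \lambda(J)_l - \lambda(I)_{p'} \le e - k - 1.
$$
Hence the sequence
$(\nu_1 + n - 1, \dots, \nu_k + n - k, n - k - 1, \dots, 0)$
has a repeated entry,
and $H^*(G, \Sigma^\nu U^\vee) = 0$ by Bott's theorem \cite[Chapter 4]{We}.
\end{proof}

The behavior at a wall is governed by Fonarev's staircase complexes \cite{Fo}.
We include a proof of what we need.

\begin{lemma} \label{lm:wall}
Let $\beta$ be a wall.
Each of $E_\sI(\beta + 0)$ and $E_\sI(\beta - 0)$
lies in the triangulated subcategory generated by the other one
and the bundles $E_\sJ(\beta \pm 0)$ with $\ell_\beta(u_\sJ) > \ell_\beta(u_\sI)$.
\end{lemma}

\begin{proof}
Write $\beta = \theta_i - \pi$.
The two bundles coincide unless $\sI$ contains the class of $i$.
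In that case they are $E_{\{i\} \cup J}$ and $E_{\{i+n\} \cup J}$
for a set $J = \{ j_2, \dots, j_k \}$ of integers strictly between $i$ and $i + n$.

Let $\pi$ be the projection to $G$
from the bundle of complete flags $U_1 \subset \dots \subset U_k = U$,
and put $L_p = (U_p / U_{p-1})^\vee$.
By Bott's theorem,
$R \pi_* \big( \bigotimes_{p=1}^k L_p^{j_p - k + p} \big)$
is zero if $j_1 \in J$,
and is a shift of $E_{\{j_1\} \cup J}$ otherwise.
The bundle $L_1$ is pulled back from $\scO_{\bP^{n-1}}(1)$.
The Koszul complex on $\bP^{n-1}$ therefore gives an exact sequence
whose terms are sums of copies of the above line bundles for $j_1 = i, \dots, i + n$,
with a single copy at each end.
Apply $R \pi_*$, and note that
$\cos(\theta_{j_1} - \beta) > -1 = \cos(\theta_i - \beta)$ for $i < j_1 < i + n$.
\end{proof}

Now fix $\theta \in \bR$ and write $u_\sI e^{-\I \theta} = x_\sI + \I y_\sI$.
Define
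$$
 G_\sI =
 \begin{cases}
  E_\sI(\theta - \pi/2 - 0) & y_\sI \le 0, \\
  E_\sI(\theta - 3\pi/2 + 0) & y_\sI > 0.
 \end{cases}
$$
Each of the two groups is part of a Kapranov collection,
and $\ell_{\theta - \pi/2}(u_\sI) = - y_\sI$.
By Lemma \ref{lm:vanishing},
the first group followed by the second is an exceptional collection.
For $0 < t \le \infty$,
let $\scG(\theta, t)$ be the subcategory generated by the $G_\sI$
with $u_\sI \notin [t, \infty) e^{\I \theta}$;
for $t = \infty$ these are all the $G_\sI$.

\begin{lemma} \label{lm:generation}
If $|\alpha - \theta| < \pi/2$ and $\ell_\alpha(u_\sI) < t \cos(\alpha - \theta)$,
then both $E_\sI(\alpha - \pi \pm 0)$ lie in $\scG(\theta, t)$.
\end{lemma}

\begin{proof}
Put
$$
 g(\sI, \alpha) = \frac{\ell_\alpha(u_\sI)}{\cos(\alpha - \theta)}
  = x_\sI + y_\sI \tan(\alpha - \theta),
$$
so that the assumption reads $g(\sI, \alpha) < t$.
There are finitely many pairs $(\sJ, \tau)$
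such that $|\tau - \theta| < \pi/2$ and $\tau - \pi$ is a wall.
We use induction on the number of those with $g(\sJ, \tau) < g(\sI, \alpha)$.

The point $u_\sI$ is not on $[t, \infty) e^{\I \theta}$,
since otherwise $g(\sI, \alpha) = x_\sI \ge t$.
Hence $G_\sI \in \scG(\theta, t)$.
Let $\tau$ move towards $\alpha$,
starting from $\theta + \pi/2 - 0$ if $y_\sI \le 0$
and from $\theta - \pi/2 + 0$ if $y_\sI > 0$.
At the start $E_\sI(\tau - \pi) = G_\sI$,
and $g(\sI, \tau) \le g(\sI, \alpha)$ throughout the motion.
When $\tau - \pi$ is a wall, possibly at $\tau = \alpha$,
the auxiliary bundles in Lemma \ref{lm:wall} satisfy
$g(\sJ, \tau) < g(\sI, \tau)$, because $\ell_{\tau - \pi} = - \ell_\tau$.
They lie in $\scG(\theta, t)$ by induction.
Thus $E_\sI(\tau - \pi)$ stays in $\scG(\theta, t)$ across each of these walls.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:Gr}]
Lemma \ref{lm:generation} with $t = \infty$ shows that
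the collection $(G_\sI)$ is full.
The categories $\scG(\theta, t)$ are generated
by an increasing chain of its subcollections.
By left mutations, one obtains a full exceptional collection
in which every $\scG(\theta, t)$ is generated by a final segment.
The complementary initial segment generates $\scG(\theta, t)^\perp$,
and its length is the number of eigenvalues on $[t, \infty) e^{\I \theta}$.
Let $\bE(\theta)$ be this initial segment for small $t > 0$.

Call $\alpha$ {\em regular} if neither $\alpha$ nor $\alpha - \pi$ is a wall.
For regular $\alpha$ with $|\alpha - \theta| < \pi/2$,
Lemmas \ref{lm:Satake} and \ref{lm:generation} show that
$[\scG(\theta, t)]$ contains $V_{\alpha - \pi}^{> - t \cos(\alpha - \theta)}$.
By \eqref{eq:orth} and Lemma \ref{lm:F}(2),
one obtains $[\scG(\theta, t)^\perp] \subset F(\theta, t)$.
This proves (R1).

For regular $\alpha$,
let $\scP_\alpha$ be generated by the $E_\sI(\alpha)$ with $\ell_\alpha(u_\sI) \ge 0$.
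In the full collection $(G_\sI)$ for $\theta = \alpha + \pi/2$,
the first group generates $\scP_\alpha$
and the second group lies in $\scP_{\alpha - \pi}$.
Hence $\scP_{\alpha - \pi}^\perp \subset \scP_\alpha$.
For any $\theta$ with $|\alpha - \theta| < \pi/2$,
Lemma \ref{lm:generation} gives $\scP_{\alpha - \pi} \subset \scG(\theta, t)$,
so that
$$
 \bE(\theta) \subset \scP_{\alpha - \pi}^\perp \subset \scP_\alpha.
$$
Given $\theta < \tilde{\theta} < \theta + 2 \pi$,
choose a regular $\alpha$ with $|\alpha - \pi - \theta| < \pi/2$
and $|\alpha - \tilde{\theta}| < \pi/2$.
Then $\alpha - \pi$ is also regular,
and we have $\bE(\theta) \subset \scP_{\alpha - \pi}$
and $\bE(\tilde{\theta}) \subset \scP_{\alpha - \pi}^\perp$.
This proves (R2).

Finally, $E_I \otimes \scO(1) = E_{I+1}$ and $\theta_{i+1} = \theta_i - 2 \pi / n$.
Hence $\scG(\theta, t) \otimes \scO(1) = \scG(\theta - 2 \pi / n, t)$,
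which gives (R3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $Y$ be defined by $f_1 = \dots = f_p = 0$ with $a_1 \ge \dots \ge a_p$.
A general hypersurface $f_1 + \sum_{i > 1} g_i f_i = 0$ of degree $a_1$
is smooth away from $Y$ by Bertini's theorem.
It is smooth along $Y$ because the $d f_i$ are independent there.
Repeating this argument, we obtain a chain
$G = Y_0 \supset Y_1 \supset \dots \supset Y_p = Y$
of smooth Fano manifolds with $Y_i \in |\scO_{Y_{i-1}}(a_i)|$.
For $i < p$ one has $n - a_1 - \dots - a_i \ge 2$,
so that the constant \eqref{eq:c} can be non-zero only at the last step.
Propositions \ref{pr:Gr} and \ref{pr:restrict} now give a radial collection on $Y$,
and Proposition \ref{pr:criterion} completes the proof.
\end{proof}

\end{document}
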